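\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathscr W}
\newcommand{\A}{\mathscr A}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Lk}{Lk}

\begin{document}

\title[Energy-minimal deformations in three dimensions]{Energy-minimal deformations\\ in three dimensions are locally Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge3$, and let $h$ minimize the $p$-harmonic energy among uniform limits of homeomorphisms between two domains $\X,\Y\subset\R^3$. We prove that $h$ is locally Lipschitz in $h^{-1}(\Y)$, whatever the shape of the domains and the boundary conditions. It obeys the same gradient estimate as a $p$-harmonic mapping, although it need not be $p$-harmonic. The proof shows that the complement of an elastic network, pulled tight without self-penetration, is nonpositively curved.
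\end{abstract}

\maketitle

\section{Introduction}

A minimizing sequence of homeomorphisms may lose injectivity in the limit. Matter can then be flattened, but it cannot pass through itself. We study the regularity of minimizers under this constraint in the physical dimension.

A continuous proper surjection $h\colon\X\to\Y$ between domains in $\R^3$ is \emph{cellular} if each fiber is the intersection of a sequence of topological closed balls, each in the interior of the preceding one. These are exactly the proper uniform limits of homeomorphisms, see \S\ref{seccell}. They are the spatial counterpart of planar monotone mappings. Call a cellular $h\in\W^{1,p}_{\loc}(\X,\R^3)$ \emph{energy-minimal} if
\[
\int_K|Dh|^p\le\int_K|Dv|^p
\]
whenever $K\subset\X$ is compact and $v\colon\X\to\Y$ is a cellular $\W^{1,p}_{\loc}$-mapping equal to $h$ outside $K$. The norm is that of Hilbert--Schmidt.

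\begin{theorem}\label{main}
Let $3\le p<\infty$. Every energy-minimal mapping $h\colon\X\to\Y$ between domains in $\R^3$ is locally Lipschitz. If $B_{2r}\Subset\X$ is a ball and the convex hull of $h(\overline B_{2r})$ lies in $\Y$, then
\begin{equation}\label{est}
\operatorname*{ess\,sup}_{B_r}|Dh|^p\le\frac{C_p}{r^3}\int_{B_{2r}}|Dh|^p .
\end{equation}
\end{theorem}

The conformal energy, $p=3$, is included. Here is the application to boundary value problems. Let $\X,\Y$ be bounded Lipschitz domains, $h_\circ\colon\overline\X\to\overline\Y$ a homeomorphism in $\W^{1,p}$, and $\mathfrak X\subset\partial\X$ a closed set, possibly empty. Let $\A$ consist of the $\W^{1,p}$-mappings which are uniform limits of homeomorphisms $\overline\X\to\overline\Y$ equal to $h_\circ$ on $\mathfrak X$. The rest of the boundary slips freely along $\partial\Y$.

\begin{theorem}\label{bvp}
For $p\ge3$, every minimizer of $\int_\X|Dh|^p$ in $\A$ is locally Lipschitz in $h^{-1}(\Y)$. A minimizer exists if $p>3$, and also if $p=3$ and $\mathfrak X=\partial\X$.
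\end{theorem}

Problems of this kind are well understood in the plane. Iwaniec and Onninen \cite{IO1} proved that weak limits of planar $\W^{1,p}$-homeomorphisms, $p\ge2$, are strong limits, and deduced the existence of minimizers. In \cite{IO2} they identified these limits with the monotone Sobolev mappings. For the Dirichlet integral, Lipschitz regularity is due to Iwaniec, Kovalev and Onninen \cite{IKO}. The tools are the Rad\'o--Kneser--Choquet theorem and holomorphic Hopf differentials. Neither is available in space; for the failure of the first see Laugesen \cite{La}. The three-dimensional Ball--Evans approximation problem has recently been solved in the preprints \cite{OA}, which we do not use. We know of no earlier gradient bound for minimizers under the present constraint in $\R^3$.

For $p$-harmonic mappings, \eqref{est} is a classical estimate of Uhlenbeck \cite{Uh}. It does not apply here, because the constraint can be active over the interior of the target.

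\begin{proposition}\label{ex}
For each $p\ge3$ there are a ball $\X$, a smooth domain $\Y$ and smooth boundary data on $\mathfrak X=\partial\X$ for which no minimizer $h\in\A$ is $p$-harmonic in $h^{-1}(\Y)$.
\end{proposition}

We claim nothing on the set $h^{-1}(\partial\Y)$, nor for energies that depend on the Jacobian. Our class is the uniform closure of the homeomorphisms, and we do not compare it with their closure in the Sobolev norm. The hypothesis $p\ge3$ enters the proof of Theorem~\ref{main} only in Step 2 of Lemma~\ref{adm}. This suggests the following.

\begin{question}
Does \eqref{est} remain true for $2\le p<3$? Does it hold in dimensions $n\ge4$?
\end{question}

The following picture motivates the proof. Where $h$ has rank two, a solid region is flattened onto a surface. Equilibrium should make this surface a saddle. Saddle surfaces in $\R^3$ have nonpositive curvature, which is the good sign in Bochner's formula.

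We have no regularity with which to justify this picture, so we replace the body by a cubical lattice of elastic strings and minimize within its isotopy class. The strings may hook around each other. Proposition~\ref{taut}, the main new step, shows that the squares of the tightened lattice are geodesic quadrilaterals in a CAT(0) space, and that the forces at its vertices satisfy a balance inequality there. A discrete Bochner inequality follows, with no contact terms in it.

Several ideas are borrowed. That nonpositive curvature of a singular target gives Lipschitz bounds goes back to Gromov, Korevaar and Schoen \cite{GS,KS}. The closest precedents for our space are the CAT(0) ramifications of Panov and Petrunin \cite{PP}, which in dimension three are governed by a hemisphere condition, and the metric-minimizing disks of Petrunin and Stadler \cite{PS}. The finiteness argument in \S\ref{secfin} is modelled on Allard and Almgren \cite{AA}, and \S\ref{seclen} uses Kneser's counting of normal surfaces.

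\section{Topological and Metric Prerequisites}

We write $\ell_e(g)$ for the length of the path that a mapping $g$ traces along an edge $e$ of a graph. PL means piecewise linear.

\subsection{Cellular mappings}\label{seccell}
We use three classical theorems.
\begin{enumerate}[(A)]
\item (Armentrout, Siebenmann \cite{Si}, Moise \cite{Mo}.) If $h\colon\X\to\Y$ is cellular and $\delta\colon\Y\to(0,\infty)$ is continuous, there is a PL homeomorphism $g\colon\X\to\Y$ with $|g-h|<\delta\circ h$.
\item (Edwards--Kirby \cite{EK}.) Let $C$ be a compact subset of an open set $O\subset\R^3$. An embedding $O\to\R^3$ close enough to the inclusion agrees near $C$ with a homeomorphism of $\R^3$ that is supported in $O$ and as close to the identity as we wish.
\item (Wright \cite{Wr}.) Let $v\colon\X\to\Y$ be a continuous proper surjection with connected fibers. Suppose that each neighborhood $W$ of a fiber contains a neighborhood whose loops are null-homologous in $W$. Then all but a locally finite family of fibers are cellular.
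\end{enumerate}
The converse of (A) is elementary: pull back small balls by the approximating homeomorphisms.

Under the hypotheses of (C), $v$ is in fact cellular. Indeed, apply (A) over a small punctured ball about an exceptional value, and pull back a round sphere. By Alexander's theorem the resulting PL sphere bounds a ball. This ball contains the exceptional fiber and lies in a prescribed neighborhood of it.

\subsection{Short curves on the boundary of a $3$-manifold}
Dehn's lemma \cite{He} says that disjoint simple loops in $\partial M$ which are null-homotopic in $M$ bound disjoint embedded disks. We combine it with a standard exchange argument.

\begin{lemma}\label{dehn}
Let $M\subset\R^3$ be a compact connected PL $3$-manifold. Let $S\subset\partial M$ be a compact surface with a Riemannian metric for which $\partial S$ is locally convex.
\begin{enumerate}[(a)]
\item If a loop is essential in $S$ and null-homotopic in $M$, there is a simple loop with these properties which is no longer.
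\item Let $b_1,\dots,b_k\subset\partial M$ be disjoint simple arcs that meet $S$ only at their ends. Assume that each joins two different geodesic boundary circles of $S$. Let $a_i$ be paths in $S$ such that the loops $a_i\cup b_i$ are null-homotopic in $M$. Then the $a_i$ can be replaced by disjoint simple arcs with this property, without increasing any of their lengths.
\end{enumerate}
\end{lemma}

\begin{proof}
Two transverse loops on the boundary of the universal cover $\widetilde M$ cross an even number of times, since both bound in $\widetilde M$.

(a) A shortest such loop is a closed geodesic. It is not a proper power, because $\pi_1(M)$ is torsion free \cite{He}. Its lifts are closed. They are simple, for otherwise a lift splits into two shorter loops, one of them essential in $S$. If two lifts cross, they cross at two points, which cut them into four arcs. Join the shortest of these to each of the two arcs of the other lift. We get two loops with corners and of no greater length, and one is essential in $S$. This contradicts minimality.

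(b) Take each $a_i$ shortest. Its lifts are minimizing geodesics in the preimage of $S$, and they meet the boundary only at their ends. Distinct lifts, of the same or of different arcs, have distinct ends. Hence they meet at most once, and transversally. The lifts of the $b_i$ are disjoint, so by parity the lifts of the $a_i$ do not meet at all.
\end{proof}

\subsection{Nonpositive curvature}\label{seccat}
Our reference is \cite{BH}. In a CAT(0) space, a triangle with sides $a,b,c$ and angle $\theta$ opposite $c$ satisfies
\begin{equation}\label{cos}
2ab\cos\theta\ge a^2+b^2-c^2 .
\end{equation}
In a quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides.

All complexes below have finitely many shapes of cells. A simply connected Euclidean complex is CAT(0) if its vertex links are CAT(1). A spherical $2$-complex is CAT(1) if neither it nor any of its vertex links contains a closed local geodesic shorter than $2\pi$ \cite[II.5]{BH}. We also need the developability theorem \cite[III.$\mathcal C$.4.17]{BH}: if the local developments of a Euclidean complex of groups have CAT(1) links, then the local groups inject into its fundamental group, and its simply connected development is CAT(0).

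\begin{lemma}\label{gnom}
Let a simply connected spherical $2$-complex be mapped into an open hemisphere, isometrically on each cell and locally injectively on each vertex link. Then it has no closed local geodesic.
\end{lemma}

\begin{proof}
Central projection onto a plane makes the cells Euclidean. It takes great circles to lines and opposite directions to opposite directions. So it preserves the property that two points of a link are at distance at least $\pi$, and hence preserves local geodesics. A cycle in a link covers a whole circle of directions, so has length at least $2\pi$. The Euclidean complex is therefore CAT(0), and has no closed local geodesic.
\end{proof}

\section{Approximation of Lengths}\label{seclen}

\begin{proposition}\label{len}
Let $h\colon\X\to\Y$ be cellular, and absolutely continuous on the edges of a finite polygonal graph $\Gamma\subset\X$. For each $\delta>0$ there is a PL homeomorphism $g\colon\X\to\Y$ with $|g-h|<\delta$ and $|\ell_e(g)-\ell_e(h)|<\delta$ for all edges $e$.
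\end{proposition}

\begin{proof}
Length is lower semicontinuous, so only the upper bound needs proof. Put $G=h(\Gamma)$.

\textbf{Step 1} \emph{(A grid in the target).} Take a randomly translated cubical grid of small mesh $w$. Almost surely $G$ misses its edges, and the vertices of $\Gamma$ are mapped off its squares. Moreover only finitely many points of $\Gamma$ are mapped into the squares, and at each of them the normal coordinate of $h$ has a nonzero derivative.

In each cube $Q$ meeting $G$, choose a point $c_Q\in G\cap Q$ nearest to the center. Let $L_e$ be the sum of $|c_Q-c_{Q'}|$ over all passages of $h(e)$ from a cube $Q$ to a neighbor $Q'$. By the area formula, the mean of $L_e$ is
\[
\int_e\sum_{i=1}^3|h_i'(t)|\,\mathbb E_{i,t}\big(|c_Q-c_{Q'}|/w\big)\,dt ,
\]
where $\mathbb E_{i,t}$ averages over the grids for which $h(t)$ lies on a square $Q\cap Q'$ normal to the $i$th axis. For $|h'|\,dt$-almost every $t$, the blow-ups of $G$ at $h(t)$ converge to the line in the direction $h'(t)$. Thus, as $w\to0$, the integrand tends to its value for that line. This value is $|h'(t)|$, since on a line the points $c_Q$ occur in order. By dominated convergence the mean of $L_e$ tends to $\ell_e(h)$. Also $L_e\ge\ell_e(h)-o(1)$ for every grid, by lower semicontinuity. We can therefore fix a grid with $w\ll\delta$ and $L_e<\ell_e(h)+\delta/2$ for all $e$.

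\textbf{Step 2} \emph{(Removing extra crossings).} Let $S$ be a square that $h(e)$ crosses $k_e$ times. Choose a thin box $B=S'\times[-\rho,\rho]$, with $S'\Subset S$, that contains $G\cap S$. We require that its lateral walls miss $G$, that it contain no image of a vertex, and that the boxes of different squares be disjoint. Fix a PL homeomorphism $g_0$ in general position, so close to $h$ that $g_0(\Gamma)$ has the same properties. We modify $g_0$ over $B$ so that each edge $e$ crosses $S$ at most $k_e$ times.

Triangulate $B$ with $n$ tetrahedra so that $g_0(\Gamma)\cap B$ lies in the $1$-skeleton. Consider the levels $S_i=S'\times\{i\eta\}$, $1\le i\le6n+2$. The normal derivatives are nonzero, so for small $\eta$ the path $h(e)$ travels between $S_i$ and $S_{i+1}$ exactly $k_e$ times. The same holds for every homeomorphism $g$ close enough to $h$. If $g_0$ was chosen close enough to $h$, then (B) gives a small homeomorphism $\psi$, supported in $B$, that equals $g\circ g_0^{-1}$ on a slightly smaller box. After a PL approximation of $\psi$, the disjoint disks $D_i=\psi^{-1}(S_i)$ have this property:
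\begin{center}
at most $k_e$ subarcs of $g_0(e)$ run from $D_i$ to $D_{i+1}$ through the region between them.
\end{center}

Put the disks into normal form by the usual compressions and isotopies \cite[Ch.~3]{He}, discarding the spheres that split off. Their boundaries stay fixed, since each disk meets each edge in $\partial B$ at most once. These moves only delete intersection points with the $1$-skeleton. Deleting points cannot increase the number of alternations between $D_i$ and $D_{i+1}$ along an arc, so the property persists.

In each tetrahedron, all but at most six of the complementary pieces are products between parallel normal disks. Hence for some $i$ the whole region between $D_i$ and $D_{i+1}$ consists of such products. Every arc of $g_0(\Gamma)$ in this region runs from $D_i$ to $D_{i+1}$. Thus $D_i$ meets $g_0(e)$ at most $k_e$ times. A homeomorphism supported in $B$ flattens $D_i$ and, away from the lateral walls, moves it into $S$. This is the required modification.

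\textbf{Step 3} \emph{(Straightening).} Move each $c_Q$ slightly into $\inte Q$. By a homeomorphism preserving every cube, gather the crossings of $Q\cap Q'$ near the segment $c_Qc_{Q'}$. Then shrink the contents of each cube towards $c_Q$, joining them radially to the crossings. The edge $e$ now has length less than $L_e+\delta/2$, and no point has moved by more than $O(w)$.
\end{proof}

\section{Taut Graphs}\label{sectaut}

Let $P\subset\R^3$ be a compact convex polytope with nonempty interior. Let $\Gamma\subset P$ be a finite polygonal graph that meets $\partial P$ only in vertices of valence one. A \emph{position} of $\Gamma$ is a polygonal graph obtained from it by an isotopy of $P$ fixing $\Gamma\cap\partial P$. Using a collar, one realizes each position by a homeomorphism fixing all of $\partial P$. A \emph{face} is a PL disk in $\inte P$ which meets $\Gamma$ exactly in its boundary. Faces are carried along by the isotopies.

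Let $\Lambda$ be the closure of the set of length vectors $(\ell_e)$ of all positions. Let $E(\ell)$ be a $\mathscr C^1$ function, tending to infinity with $|\ell|$, whose \emph{tensions} $\tau_e=\partial E/\partial\ell_e$ are nonnegative, and positive when $\ell_e>0$. Then $E$ attains its minimum on $\Lambda$.

A triangulation $T$ of $P$ gives a decomposition into handles $H_\sigma$, $\sigma\in T$: balls about the vertices, tubes along the edges, and so on. A \emph{model} is a position which lies in the balls and tubes, and which runs through each tube in strands parallel to its core. The points of $\Gamma\cap\partial P$ are to be vertices of $T$. As the handles are made thin, each edge $e$ collapses to a path in the $1$-skeleton of $T$. The lengths $\ell_e$ of these paths form the \emph{length vector of the model}. It belongs to $\Lambda$.

\begin{proposition}\label{taut}
There is a model whose length vector minimizes $E$ on $\Lambda$, with the mesh of $T$ as small as we please. For such a model there are a CAT(0) space $Z$ and a $1$-Lipschitz projection $Z\to P$ with the following properties.
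\begin{enumerate}[(a)]
\item The collapsed boundary of each face lifts to a closed polygon in $Z$ whose sides are geodesics of lengths $\ell_e$.
\item Let $e_0,\dots,e_m$ be the edges at an interior vertex of $\Gamma$, with $\ell_{e_0}>0$. For $1\le i\le k$, let $e_0,e_i$ be consecutive sides of a face, with $\ell_{e_i}>0$, and let these faces have disjoint interiors. Let $\theta_i$ be the angle of the corresponding polygon at that corner, and put $\theta_i=\pi$ for $i>k$. Then
\begin{equation}\label{bal}
\tau_{e_0}+\sum_{i=1}^m\tau_{e_i}\cos\theta_i\le0 .
\end{equation}
\item If the polygon of a face has perimeter $r$, then a curve in the face parallel and close to its boundary is null-homotopic in $P\setminus\Gamma$ within a set of diameter at most $2r+3\operatorname{mesh}T$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{A minimizing model exists}\label{secfin}
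Take positions $\gamma_j$ whose length vectors tend to a minimizer $\ell$, and evaluate the tensions at $\ell$. Pass to a subsequence along which the constant speed parametrizations converge uniformly, with limit image $G$. Assume also that arclength on $\gamma_j$, weighted by the tensions, converges to a measure $\mu$. Edges of zero tension converge to points.

We claim that $G$ is a finite union of segments and points. Fix $y\in G$. Let $n_j(\rho)$ count the points of $\gamma_j$ at distance $\rho$ from $y$, weighted by the tensions. Put $n=\liminf n_j$ and $m(\rho)=\mu(B(y,\rho))$. The finite values of $n$ are sums of tensions, so they lie in a closed discrete set. By Fatou's lemma, $dm\ge n\,d\rho$.

For small generic $\rho$, scale the part of $\gamma_j$ in $B(y,\rho)$ by the factor $1-t$ and rejoin it to the sphere by radial segments. This is again a position, also when $y\in\partial P$. Let $j\to\infty$ along a subsequence realizing $n(\rho)$, and then let $t\to0$. Minimality gives
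\[
m(\rho)\le\rho\,n(\rho)\qquad\text{for almost every small }\rho .
\]
Hence $m(\rho)/\rho$ is nondecreasing, and $n_0=\operatorname{ess\,lim\,inf}_{\rho\to0}n(\rho)$ is finite. By discreteness we can choose such a $\rho$ with $n(\rho)=n_0$ and $n\ge n_0$ almost everywhere on $(0,\rho)$. Then
\[
\rho n_0\le\int_0^\rho n\le m(\rho)\le\rho n_0 .
\]
So in $B(y,\rho)$ the length of $\gamma_j$ exceeds the variation of $|\gamma_j-y|$ by $o(1)$. The limit paths therefore move only radially in the punctured ball. They reach $y$ along at most $n_0/\min\{\tau_e:\tau_e>0\}$ rays. Of the remaining radial arcs, only finitely many enter $B(y,\rho/2)$, as the total length is finite. Thus $G$ is a finite star near $y$, and the claim follows by compactness.

Let $\sigma$ be one of the segments of $G$. For $z\in\sigma$, let $\mathbf m_j(z)$ be the vector counting the crossings of the various edges of $\gamma_j$ with a small normal disk at $z$. Choose the disks of different segments disjoint. Along a subsequence, the distribution of $\mathbf m_j$ under length on $\sigma$ converges to a measure $\nu_\sigma$ of mass $|\sigma|$, and $\sum_\sigma\int\mathbf m\,d\nu_\sigma\le\ell$ coordinatewise.

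A set of nonnegative integer vectors has only finitely many minimal elements. Move the mass of $\nu_\sigma$ down to the minimal elements of its support. For large $j$, each of these occurs as $\mathbf m_j(z)$ at some generic $z$ away from the ends of $\sigma$. Fix such a $j$. The corresponding disks cut a thin neighborhood of $G$, which contains $\gamma_j$, into balls. Shrink these balls, and stretch a product neighborhood of each disk along $\sigma$ to a length equal to the mass of its vector. We obtain a model with length vector at most $\ell$. It is minimizing, and remains so when $T$ is subdivided.

\subsection{No short loop dies at a junction}
Fix a minimizing model, again called $\Gamma$, and a vertex $y$ of $T$. From now on $o(1)$ refers to making the handles thin. Fix a small $R>0$. At a cost $o(1)$ in length, the graph in $B(y,R)$ consists of a tangle of size $o(1)$ at $y$ and of radial strands.

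Let $\Lk(y)\subset\mathbb S^2$ be the set of directions from $y$ into $P$, and let $S_y$ be $\Lk(y)$ punctured at the directions of the strands. The punctures belonging to an edge $\sigma$ of $T$ lie in a disk $D_\sigma$, which shrinks to the direction of $\sigma$. Let $M_y$ be the complement of the graph in $P\cap\overline B(y,t)$, where $t<R$ is fixed. It is homeomorphic to $H_y\setminus\Gamma$, and $S_y$ lies on its boundary.

To apply Lemma~\ref{dehn}, we remove a very thin regular neighborhood of the graph. We then enlarge the spherical metric conformally, very near the punctures, so that their boundary circles become geodesic. This leaves unchanged the lengths of finitely many given curves in $S_y$, and adds arbitrarily little to arcs that end at punctures.

\begin{lemma}\label{short}
Let $\Omega\subset\Lk(y)$ be a convex polygon in an open hemisphere, and let $L<2\pi$. If the handles are thin enough, every loop in $\Omega\cap S_y$ of length at most $L$ that is null-homotopic in $M_y$ is null-homotopic in $\Omega\cap S_y$.
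\end{lemma}

\begin{proof}
Suppose this fails for arbitrarily thin handles. Fix $\theta$ with $L<4\theta<2\pi$. By Lemma~\ref{dehn}(a) there is a simple polygonal counterexample of length less than $4\theta$. It bounds a disk $\Delta\subset\Omega$ containing at least one puncture, and by Dehn's lemma it bounds a disk in $M_y$. The two disks enclose a ball. The part of the graph in this ball has all its ends on $\Delta$.

By Lemma~\ref{gnom}, the disk $\Delta$ is CAT(1) in its inner metric. Take two points bisecting $\partial\Delta$, and let $o$ be the midpoint of the geodesic between them. Spherical comparison places $\partial\Delta$ within distance $\theta$ of $o$. Geodesics from $o$ extend to the boundary, so the same is true of all of $\Delta$.

Isotope the enclosed part of the graph into a tiny neighborhood of $y+to$. Its ends can be made to run to their punctures along disjoint arcs in $\Delta$ of length at most $\theta$, obtained by perturbing the tree of geodesics from $o$. The cones over these arcs are flat, and they miss each other and the other strands. Straighten each end within its cone, out to radius $R$. Its length, formerly $R+o(1)$, is now at most
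\[
\sqrt{R^2+t^2-2Rt\cos\theta}+o(1).
\]
For small fixed $t$ the square root is less than $R$. In the limit we get a vector of $\Lambda$ in which some edge is shorter and none is longer. This contradicts minimality.
\end{proof}

\subsection{The space $Z$}
Consider the groups $\pi_1(H_\sigma\setminus\Gamma)$, $\sigma\in T$. They are trivial for triangles and tetrahedra. For an edge $\sigma$ at $y$ the group is $\pi_1(D_\sigma\cap S_y)$. Each of its elements has length $o(1)$, so it injects into $\pi_1(M_y)$ by Lemma~\ref{short}.

We thus have a complex of groups over $T$. By van Kampen's theorem its fundamental group is $\pi_1(P\setminus\Gamma)$; see \cite{Co}. Let $Z$ have one Euclidean copy of $\sigma$ for each component of the preimage of $H_\sigma\setminus\Gamma$ in the universal cover of $P\setminus\Gamma$, glued according to adjacency. Once developability is known, $Z$ is the simply connected development.

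The link $\mathcal L_y$ of the local development at $y$ is obtained as follows. Take the preimage $\widetilde S_y$ of $S_y$ in the universal cover of $M_y$, and collapse each component lying over a disk $D_\sigma$ to a point. A path in $\mathcal L_y$ gives a path in $\widetilde S_y$, once we join its entry and exit points within the collapsed components. This adds $o(1)$ to the length. The vertex links of $\mathcal L_y$ cover the corresponding circles or arcs of directions in $\Lk(y)$, so they have no cycles shorter than $2\pi$.

Suppose that $\mathcal L_y$ has a closed local geodesic $c$ shorter than $2\pi$. Its projection to $\mathbb S^2$ lies in an open hemisphere. Choose a convex polygon $\Omega$ in this hemisphere which is a neighborhood of the projection in $\Lk(y)$, with no direction of an edge on its relative boundary. The loop in $S_y$ given by $c$ is null-homotopic in $M_y$. By Lemma~\ref{short} it is null-homotopic in $\Omega\cap S_y$.

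Hence $c$ lifts to the universal cover of $\Omega\cap S_y$, with the components over the $D_\sigma$ collapsed. These components are simply connected in both covers, so the vertex links are the same, and the lift is still a closed local geodesic. This contradicts Lemma~\ref{gnom}. Thus every $\mathcal L_y$ is CAT(1). By \S\ref{seccat}, the space $Z$ is CAT(0), and the lifts of all the pieces $H_\sigma\setminus\Gamma$ are simply connected.

The interior of a face lifts to the universal cover of $P\setminus\Gamma$. A curve close to its boundary then traces a closed edge path in $Z$, with sides of lengths $\ell_e$. This is the polygon of the face. It lies in a ball of radius $r$ in $Z$, which is convex, so it contracts in the subcomplex of simplices meeting that ball. The lifted pieces are simply connected and their intersections are connected. Therefore the curve contracts in the union of the corresponding pieces. This proves (c).

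\subsection{The balance inequality}
We prove (b), reading $\theta_i$ as the angle between the initial segments of the two sides. Let the vertex lie in $H_y$, and consider the indices with $\theta_i<\pi$.

The corner of the $i$th face cuts the boundary of the regular neighborhood of the graph in an arc $b_i$. It runs from the first exit of $e_0$ to the first exit of $e_i$, and these arcs are disjoint. By the description of $\mathcal L_y$, there is a path $a_i$ in $S_y$, of length at most $\theta_i+o(1)$, such that $a_i\cup b_i$ is null-homotopic in $M_y$. By Lemma~\ref{dehn}(b) we may take the $a_i$ simple and disjoint. Dehn's lemma then gives embedded triangles with sides on $e_0$, on $e_i$ and on $a_i$. Their interiors miss the graph and each other.

Slide the vertex along $e_0$ to the sphere of radius $t$, and push each of these $e_i$ across its triangle onto $a_i$. Then straighten $e_i$ in the flat cone over $a_i$, out to radius $R$. As $\theta_i<\pi$, it stays away from the small tangle at $y$. Its length changes by at most $-t\cos\theta_i+O(t^2)+o(1)$. The remaining edges trail along the old track of $e_0$ and gain at most $t+o(1)$, while $e_0$ loses $t-o(1)$. Make the handles thin, and then let $t\to0$. Minimality gives \eqref{bal}.

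Finally, insert a vertex of valence two where a side of a polygon passes through a ball $H_y$, making an angle $\theta$. The same variation gives $\tau_e(1+\cos\theta)\le0$, so $\theta=\pi$. The sides are local geodesics in a CAT(0) space, hence geodesics. This proves (a) and completes the proof of Proposition~\ref{taut}.\qed

\section{Proof of Theorem \ref{main}}

We may assume that the homeomorphisms approximating $h$ preserve orientation. Choose a convex polytope $P\subset\Y$ with $h(\overline B_{2r})\subset\inte P$, and put
\[
U=h^{-1}(\inte P),\qquad O=\X\setminus h^{-1}(P).
\]
The set $O$ is connected, since $h$ is proper and has connected fibers. A continuous function has only countably many levels of positive measure and only countably many local maximum values. So, after a slight dilation of $P$, the set $h^{-1}(\partial P)$ has measure zero and lies in $\overline O$. Fix a polyhedral open set $N$ with $h^{-1}(P)\subset N\Subset\X$.

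\subsection{The lattice problem}
Take a translate of $\e\mathbb Z^3$. Let $\Gamma_\e$ consist of the edges $[x,x+\e\mathbf e_i]$, where $x\in N$ is a lattice point. For a mapping of $\Gamma_\e$, denote the length of the image of this edge by $\e\,l_i(x)$, and put
\[
s=l_1^2+l_2^2+l_3^2,\qquad V=s^{p/4}.
\]
We regard lattice functions as piecewise constant and write $\sum_x$ for $\e^3$ times the lattice sum. Also $f^i(x)=f(x+\e\mathbf e_i)$ and $\nabla_if=(f^i-f)/\e$.

By Fubini's theorem and the continuity of translations in $\mathscr L^p$, we can choose the lattices so that $h$ is absolutely continuous on $\Gamma_\e$ and its $l_i$ tend to $|\partial_ih|$ in $\mathscr L^p(N)$. Proposition~\ref{len} gives PL homeomorphisms $g_\e\to h$ whose $l_i$ have the same limit. We take $g_\e(\Gamma_\e)$ transverse to $\partial P$.

Minimizers are not known to be unique, so we include a weight that will let us return to $h$. Fix $\varphi\in\mathscr C_0^\infty(U)$ and a small $\kappa>0$, and put $\omega=1-\kappa\varphi$. Apply Proposition~\ref{taut} to the graph $g_\e(\Gamma_\e)\cap P$, with $\operatorname{mesh}T\le\e$ and
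\[
E=\sum_x\omega\,s^{p/2}.
\]
The parts of the edges outside $P$ keep their lengths. From now on $l_i,s,V$ refer to the minimizing model, and $v_\e(x)$ is the collapsed position of the vertex $x$. Thus $|\nabla_iv_\e|\le l_i$. Up to a common factor, the tension of the edge $[x,x+\e\mathbf e_i]$ is $a(x)l_i(x)$, where
\[
a=\omega\,s^{(p-2)/2}.
\]
For small $\e$, every lattice square in a given compact subset of $U$ is a face.

\subsection{A discrete Bochner inequality}

\begin{lemma}\label{boch}
There are lattice functions $B_{ik}$ with $|B_{ik}|\le C(s+s^k)$ such that, for every $\eta\ge0$ supported in a fixed compact subset of $U$ and all small $\e$,
\begin{equation}\label{db}
\sum_x\big(\eta\,\nabla a\cdot\nabla s+F\cdot\nabla\eta\big)\le0,\qquad
F_i=a\nabla_is+\sum_kB_{ik}\nabla_ka .
\end{equation}
If $\nabla_iv_\e\to\partial_iv$ and $l_i\to|\partial_iv|$ in $\mathscr L^p$, then $B_{ik}\to2\langle\partial_iv,\partial_kv\rangle$ locally in measure.
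\end{lemma}

\begin{proof}
Apply \eqref{bal} at both ends of the edge $[x,x+\e\mathbf e_k]$, using the four squares that contain it. Multiply by $2\eta(x)l_k(x)$ and sum over $x$ and $k$. Edges of length zero contribute nothing. We group the terms by squares, and divide all distances in $Z$ by $\e$.

For $i\ne k$, consider the quadrilateral $q_1q_2q_3q_4$ of the square with corners $x$, $x+\e\mathbf e_k$, $x+\e\mathbf e_k+\e\mathbf e_i$, $x+\e\mathbf e_i$. Its sides are
\[
L=|q_1q_2|=l_k,\quad L'=|q_4q_3|=l_k^i,\quad A=|q_1q_4|=l_i,\quad A'=|q_2q_3|=l_i^k,
\]
where the superscripts denote shifts. Its diagonals are $d_1=|q_2q_4|$ and $d_2=|q_1q_3|$. By \eqref{cos}, its four corners contribute at least
\begin{equation}\label{four}
\begin{split}
&\eta\,\big[a(A^2+L^2-d_1^2)+a^k(A'^2+L^2-d_2^2)\big]\\
&\qquad+\eta^i\big[a(A^2+L'^2-d_2^2)+a^k(A'^2+L'^2-d_1^2)\big].
\end{split}
\end{equation}
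The remaining terms come from pairs of consecutive collinear edges. Such a pair contributes $2(\eta^kL'-\eta L)(a^kL'-aL)$. This is exactly \eqref{four} for $i=k$, with $A=L$, $A'=L'$, $d_1=0$ and $d_2=L+L'$.

In all cases $d_1^2+d_2^2\le A^2+A'^2+L^2+L'^2$. Increase $d_1^2$ and $d_2^2$ by the same amount until equality holds. This decreases \eqref{four}. With
\[
\alpha=\tfrac12(A'^2-A^2),\quad\lambda=\tfrac12(L'^2-L^2),\quad B_{ik}=\alpha+\lambda+\tfrac12(d_2^2-d_1^2),
\]
the result is
\[
2\eta\,(a^k-a)\,\alpha+2a\,(\eta^i-\eta)\,\lambda+(\eta^i-\eta)(a^k-a)B_{ik}.
\]
Since $\sum_i2\alpha=s^k-s$ and $\sum_k2\lambda=s^i-s$, summation gives \eqref{db}. The sides are geodesics, so $L'\le L+A+A'$. This gives the bound on $B_{ik}$.

Under the convergence hypothesis, $\alpha,\lambda\to0$. For $i\ne k$, the diagonals are at least as long as their Euclidean projections, which tend to $|\partial_iv\mp\partial_kv|$. The sum of their squares is at most $2|\partial_iv|^2+2|\partial_kv|^2+o(1)$. Hence $d_1$ and $d_2$ tend to these same limits, and the last assertion follows. For $i=k$ it is immediate.
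\end{proof}

For $q=p/2>1$ and $s,s'\ge0$ we have the elementary inequalities
\begin{gather*}
(s'^{\,q-1}-s^{q-1})(s'-s)\ge c\,(s'^{\,q/2}-s^{q/2})^2,\\
s^{q-1}|s'-s|+(s+s')\,|s'^{\,q-1}-s^{q-1}|\le C\,|s'^{\,q}-s^q| .
\end{gather*}
Put $V^*=V+\sum_kV^k$. Since $|\nabla\omega|\le C\kappa$, these inequalities give
\begin{equation}\label{struct}
\begin{split}
\nabla a\cdot\nabla s&\ge c|\nabla V|^2-C\kappa V^*|\nabla V|,\\
F_i&=\sum_kM^\e_{ik}\,(V+V^k)\nabla_kV+O\big(\kappa(V^*)^2\big).
\end{split}
\end{equation}
Here the coefficients
\[
M^\e_{ik}=\big(\delta_{ik}\,a\nabla_ks+\omega^kB_{ik}\nabla_k(s^{q-1})\big)\big/\nabla_k(s^q)
\]
are uniformly bounded. When $s^k=s$ we read the quotient as its limit, or as zero if $s=0$.

Take $\eta=\zeta^2$ with $\zeta\in\mathscr C_0^\infty(U)$. Note that $\nabla_i\eta=2\zeta\nabla_i\zeta+\e(\nabla_i\zeta)^2$ and $\e|\nabla V|\le CV^*$. Young's inequality then yields
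\begin{equation}\label{cacc}
\sum_x\zeta^2|\nabla V|^2\le C(\zeta,\varphi)\sum_xs^{p/2},
\end{equation}
and the right side is bounded uniformly in small $\e$ and $\kappa$.

\subsection{The limit is a competitor}
Let $\e\to0$, allowing $\kappa$ to vary. Along a subsequence, the multilinear interpolants of $v_\e$ converge weakly in $\W^{1,p}_{\loc}(N)$ to a mapping $v$. It equals $h$ almost everywhere outside $U$, and $v(U)\subset P$. Set $v=h$ on all of $\X\setminus U$.

\begin{lemma}\label{adm}
The mapping $v\colon\X\to\Y$ is cellular.
\end{lemma}

\begin{proof}
By \eqref{cacc} and the Sobolev inequality, $V$ is bounded in $\mathscr L^6_{\loc}(U)$. So the $l_i$ are bounded in $\mathscr L^{3p}_{\loc}(U)$. Thus $v$ is continuous in $U$, and $v_\e\to v$ and $\e l_i\to0$ locally uniformly there. Let $f_\e\colon\X\to\Y$ be a homeomorphism that equals $g_\e$ outside $g_\e^{-1}(P)$ and carries the lattice to a very thin copy of the model.

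\textbf{Step 1} \emph{(Degree).} We claim that for open $W\Subset U$,
\begin{equation}\label{deg}
\deg(v,W,y)=1\qquad\text{whenever } y\in v(W)\setminus v(\partial W).
\end{equation}
Let $W_\e$ be the union of the lattice cubes in $W$, and let $x_\e$ be lattice points tending to a preimage of $y$ in $W$. The cycle $f_\e(\partial W_\e)$ winds once about $f_\e(x_\e)$. Replace each of its faces by the small singular disk of Proposition~\ref{taut}(c). Each replacement adds a $2$-cycle in $P\setminus f_\e(\Gamma_\e)$. Such a cycle does not wind about $f_\e(x_\e)$, because the graph joins this point to the exterior of $P$. The new cycle is uniformly close to $v|_{\partial W_\e}$, which proves \eqref{deg}. In particular $v(W)$ lies in the convex hull of $v(\partial W)$.

\textbf{Step 2} \emph{(Continuity across $\partial U$).} Let $z\in\partial U$ and $\delta>0$. Since $v\in\W^{1,3}_{\loc}(\X)$, the Sobolev inequality on spheres gives
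\[
\big(\operatorname*{osc}_{\partial B(z,\rho)}v\big)^3\le C\rho\int_{\partial B(z,\rho)}|Dv|^3
\]
for almost every small $\rho$. The right side has essential lower limit zero as $\rho\to0$. All small spheres about $z$ meet $O$, because $O$ is connected and $z\in\overline O$. So there are arbitrarily small balls $B$ about $z$ with $|v-h(z)|<\delta$ on $U\cap\partial B$. Call them good.

Fix a good ball $B$ about $z$, so small that $|h-h(z)|<\delta$ on $\overline B$, and let $x\in U\cap B$. Cover $\partial U\cap\overline B$ by finitely many good balls centered on this set, with closures missing $x$. Removing these closures from $U\cap B$ leaves an open set $W\Subset U$ with $|v-h(z)|<2\delta$ on $\partial W$. By Step 1, $|v(x)-h(z)|\le2\delta$. Thus $v$ is continuous in $\X$. It is proper, since it equals $h$ outside a compact set.

\textbf{Step 3} \emph{(Connected fibers).} For $y\in\inte P$ we have $\deg(v,U,y)=\deg(h,U,y)=1$. By \eqref{deg} and additivity of the degree, the fiber is nonempty and connected. For $y\in\partial P$, the part of the fiber outside $U$ is the continuum $h^{-1}(y)$. If the fiber were disconnected, it would have a nonempty open and closed part which is compact in $U$. By \eqref{deg}, $v(U)$ would then contain a neighborhood of $y$, which is impossible. Over $\Y\setminus P$ the fibers are those of $h$.

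\textbf{Step 4} \emph{(Acyclic fibers).} Let $y\in P$. Let $W\subset N$ be a compact PL manifold neighborhood of $v^{-1}(y)$, so small that the convex hull of $h(W)$ lies in $\Y$. Put $3\rho=\operatorname{dist}(y,v(\partial W))$. Take a loop $c$ in $\inte W$ with $v(c)\subset B(y,\rho)$. Take a loop $c'$ outside $W$, so near $\partial W$ that $v(c')$ misses $\overline B(y,2\rho)$.

We may assume that both loops consist of segments parallel to the axes. Translate them slightly and round them to lattice loops. By Fubini's theorem and Fatou's lemma, for almost every translation these lattice loops have bounded one-dimensional $p$-energy along a subsequence. Their images under $f_\e$ then converge uniformly to $v(c)$ and $v(c')$. So these images are separated by a sphere and have linking number zero.

The loop $c$ bounds in $\X$, since $g_\e(c)$ lies in a convex subset of $\Y$. Its linking number with $c'$ is thus an intersection number in $\X$, which $f_\e$ preserves. Hence $c$ and $c'$ have linking number zero. Such loops $c'$ generate $H_1(\R^3\setminus W)$, so $c$ is null-homologous in $W$ by Alexander duality. Now apply (C) and the remark after it.
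\end{proof}

\subsection{Strong convergence}
Put $I=\int_N|Dh|^p$ and $J=\int\varphi|Dh|^p$. By Lemma~\ref{adm} and the minimality of $h$, every subsequential limit $v$ satisfies
\begin{equation}\label{low}
I\le\int_N|Dv|^p\le\liminf\sum_xs^{p/2}.
\end{equation}
For fixed $\kappa$, comparison with $g_\e$ gives
\[
\limsup_{\e\to0}\sum_x(1-\kappa\varphi)s^{p/2}\le I-\kappa J .
\]
Together these show that $\liminf\sum_x\varphi s^{p/2}\ge J$ and $\limsup\sum_xs^{p/2}\le I+C\kappa$. Choose a diagonal sequence, with both $\e\to0$ and $\kappa\to0$, along which $\sum_xs^{p/2}\to I$ and $\liminf\sum_x\varphi s^{p/2}\ge J$.

For its limit $v$, equality holds throughout \eqref{low}. Since $|\nabla_iv_\e|\le l_i$, uniform convexity gives $\nabla_iv_\e\to\partial_iv$ and $l_i\to|\partial_iv|$ in $\mathscr L^p$. In particular,
\begin{equation}\label{sel}
\int\varphi\,|Dh|^p\le\int\varphi\,|Dv|^p .
\end{equation}

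\subsection{The gradient bound}
Now let $V$ denote $|Dv|^{p/2}$. The lattice functions $s^{p/4}$ converge to it in $\mathscr L^2$. By \eqref{cacc}, their difference quotients converge weakly in $\mathscr L^2_{\loc}(U)$, and $V\in\W^{1,2}_{\loc}(U)$. By Lemma~\ref{boch}, the bounded matrices $M^\e$ converge in measure on $\{V>0\}$ to
\[
M=\frac2p\Big(\mathrm{Id}+(p-2)\frac{Dv^{\mathsf T}Dv}{|Dv|^2}\Big).
\]
Put $M=\mathrm{Id}$ where $V=0$. The coefficients of $\nabla_kV$ in the second line of \eqref{struct} thus converge strongly in $\mathscr L^2_{\loc}$ to $2VM_{ik}$. Passing to the limit in \eqref{db}, we obtain
\begin{equation}\label{cb}
c_p\int\eta\,|\nabla V|^2+\int V\,M\nabla V\cdot\nabla\eta\le0
\end{equation}
for all Lipschitz $\eta\ge0$ with compact support in $U$.

We wish to take $\eta=\zeta^2\psi(V)$, where $\psi(V)=\min(V,m)^\beta$ and $\beta\ge1$. To justify this, extend $V$ from a neighborhood of $\operatorname{supp}\zeta$ to a nonnegative function in $\W^{1,2}(\R^3)$. Let $V_\delta$ be its convolution with the normalized kernel $e^{-|x|/\delta}$. Then $|\nabla V_\delta|\le V_\delta/\delta$, so on $\{V_\delta\le m\}$ we have
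\[
V|\nabla V_\delta|\le m|\nabla V_\delta|+m|V-V_\delta|/\delta .
\]
The right side is bounded in $\mathscr L^2$. Hence $V\nabla\psi(V_\delta)\to V\psi'(V)\nabla V$ weakly in $\mathscr L^2$, and we may let $\delta\to0$ in \eqref{cb} with $\eta=\zeta^2\psi(V_\delta)$.

The term containing $\psi'$ is nonnegative, because $M$ is positive definite. Drop it, apply Young's inequality, and let $m\to\infty$. This gives
\[
\int\zeta^2V^\beta|\nabla V|^2\le C_p\int|\nabla\zeta|^2V^{\beta+2}.
\]
The case $\beta=0$ follows directly from \eqref{cb}. Moser's iteration, with $\beta+2=2\cdot3^j$, now yields
\begin{equation}\label{moser}
\operatorname*{ess\,sup}_{B_r}|Dv|^p\le\frac{C_p}{r^3}\int_{B_{3r/2}}|Dv|^p .
\end{equation}

The mapping $v$ depends on $\varphi$, but the constant in \eqref{moser} does not. Let $\varphi_1\in\mathscr C_0^\infty(B_r)$ be nonnegative with integral one. Let $\varphi_2\in\mathscr C_0^\infty(B_{2r})$ equal $1$ on $B_{3r/2}$, with $0\le\varphi_2\le1$. For $\varphi=\varphi_1-C_pr^{-3}\varphi_2$, the right side of \eqref{sel} is nonpositive. Therefore
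\[
\int\varphi_1|Dh|^p\le\frac{C_p}{r^3}\int_{B_{2r}}|Dh|^p .
\]
As $\varphi_1$ is arbitrary, \eqref{est} follows. Every point of $\X$ is the center of a ball to which \eqref{est} applies, so Theorem~\ref{main} is proved.\qed

\section{Boundary Value Problems}

\subsection{Proof of Theorem \ref{bvp}}
For existence it is enough that a minimizing sequence be equicontinuous. If $p>3$, this is Morrey's inequality. Let $p=3$ and $\mathfrak X=\partial\X$. For a ball $B$, the oscillation of a homeomorphism on $\X\cap B$ equals its oscillation on the boundary of that set, and this property passes to uniform limits. On $\partial\X$ the oscillation is controlled by $h_\circ$. On $\partial B$, for suitable radii, it is controlled by the Sobolev inequality on spheres, applied to a $\W^{1,3}$-extension. This gives a common modulus of continuity.

Let $h$ be a minimizer and $\X'=h^{-1}(\Y)$. Then $h\colon\X'\to\Y$ is cellular. By Theorem~\ref{main}, it suffices to show that a cellular Sobolev mapping $v\colon\X'\to\Y$, equal to $h$ outside a compact set $K$, belongs to $\A$ when extended by $h$.

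Choose a compact polyhedral manifold $C\subset\Y$ whose interior contains $h(K)\cup v(K)$. Let $h_j\to h$ be homeomorphisms as in the definition of $\A$, and let $v_j\to v$ be given by (A). Near $\partial C$, the mappings $v_j\circ h_j^{-1}$ tend to the identity. By (B) they agree there with homeomorphisms $\psi_j\to\mathrm{id}$ that have compact support in $\Y$. Take $v_j$ on $h_j^{-1}(C)$ and $\psi_j\circ h_j$ elsewhere. This is a proper local homeomorphism $\X\to\Y$ of degree $\pm1$, hence a homeomorphism. It equals $h_j$ near $\partial\X$, and it tends uniformly to $v$.\qed

\subsection{Proof of Proposition \ref{ex}}
We start from a $p$-harmonic homeomorphism whose Jacobian vanishes at one point, in the spirit of Wood's harmonic example \cite{Wo}. Where $Du\ne0$, the system $\operatorname{div}(|Du|^{p-2}Du)=0$ is analytic and elliptic. The Cauchy--Kovalevskaya theorem gives solutions $u_t(x,y,z)$ near the origin, analytic also in the small parameter $t$, with
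\[
u_t(x,y,0)=(x,\,y,\,xy),\qquad\partial_zu_t(x,y,0)=\big(-y,\,-x,\,-t-\tfrac12(x^2+y^2)\big).
\]
Write $O_k$ for terms of order at least $k$. For $t=0$, both $\nabla|Du_0|^2$ and the gradient of the third component vanish at the origin. The system therefore gives
\[
u_0=\big(x-yz+O_3,\ \ y-xz+O_3,\ \ xy-\tfrac12z(x^2+y^2)+\tfrac13z^3+O_4\big).
\]
Hence $\det Du_0=z^2+\frac12(x^2+y^2)+O_3$. Along the level curves of the first two components, the third is strictly increasing. So $u_0$ is injective on a small closed ball $\overline\X$ about the origin, and is a local diffeomorphism off the origin. On the other hand, $\det Du_t(0)=-t$.

Let $\chi$ be a cutoff equal to $1$ near $\partial\X$ and to $0$ near the origin. For small $t>0$, the mapping $h_\circ=u_0+\chi(u_t-u_0)$ is a homeomorphism onto a smooth domain $\Y_t$. Suppose that for a sequence $t\to0$ there are minimizers $h_t\in\A$ which are $p$-harmonic in $h_t^{-1}(\Y_t)$.

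The mapping $u_0$ is the only unconstrained minimizer with its boundary values. By equicontinuity, $h_t\to u_0$ uniformly. Thus $h_t$ is $p$-harmonic in $\frac34\X$ for small $t$. By \cite{Uh} and Schauder estimates, the convergence is locally smooth there.

In the shell $\X\setminus\frac12\overline\X$, take the $p$-harmonic mapping with the boundary values of $h_t$. By the implicit function theorem it is $\mathscr C^1$-close to $u_0$, hence a diffeomorphism. Replacing $h_t$ by it in the shell gives a cellular mapping, which belongs to $\A$ by (A). Minimality and strict convexity show that it coincides with $h_t$. So $h_t$ is $p$-harmonic throughout $\X$, and $h_t=u_t$. But the Jacobian of $u_t$ takes both signs, which is impossible for a smooth uniform limit of homeomorphisms. This contradiction proves the proposition, with $\Y=\Y_t$ for any small $t>0$.\qed

\end{document}
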